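\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The degenerate $2$-Hessian equation and minimal hypersurfaces]
{Interior regularity for the degenerate $2$-Hessian equation and minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study when solutions of $\sigma_2[D^2u]=f\ge0$, $f\in C^{1,1}$, have locally bounded second derivatives, in every dimension and without assumptions on the domain or the boundary values. We prove that singularities are confined to generalized minimal hypersurfaces contained in $\{f=0\}$. For real analytic $f\not\equiv0$, all local solutions are $C^{1,1}$ if and only if $\{f=0\}$ contains no piece of a minimal hypersurface. When the zero set is a minimal hypersurface, the threshold between regularity and the existence of singular solutions is the sign of the first eigenvalue of $-\Delta-3|A|^2$. In particular, an area minimizing zero set need not produce singularities. For $3\le k\le n-1$, every minimal submanifold of codimension $k-1$ locally carries a singular solution of $\sigma_k[D^2u]=1$.
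\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a domain. We are concerned with the interior regularity of solutions of
\begin{equation}\label{eq}
\sigma_2[D^2u]=f\ge0\quad\text{in }\Omega,\qquad f\in C^{1,1}_{\rm loc}(\Omega).
\end{equation}
Here $\sigma_k[H]$ is the $k$-th elementary symmetric function of the eigenvalues of $H$, and $\Gamma_k$ is the cone of symmetric matrices with $\sigma_1,\dots,\sigma_k>0$. A smooth function is \emph{admissible} if its Hessian lies in $\Gamma_2$.

Solutions are continuous and are understood in the viscosity sense. A function is a subsolution if each $C^2$ function $\phi$ touching it from above satisfies $D^2\phi\in\overline\Gamma_2$ and $\sigma_2[D^2\phi]\ge f$ at the contact point. It is a supersolution if each $\phi$ touching it from below with $D^2\phi\in\Gamma_2$ satisfies $\sigma_2[D^2\phi]\le f$ there. We write $Z=\{x\in\Omega:f(x)=0\}$.

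Caffarelli-Nirenberg-Spruck \cite{CNS} solved the Dirichlet problem for $\sigma_k[D^2u]=f>0$. For $f\ge0$, global $C^{1,1}$ estimates were obtained by Krylov \cite{Kr} and Ivochkina-Trudinger-Wang \cite{ITW} when $f^{1/k}\in C^{1,1}$. The optimal condition $f^{1/(k-1)}\in C^{1,1}$ was reached by Guan-Trudinger-Wang \cite{GTW} for $k=n$, and recently by Lyu \cite{Lyu} for $k=2$. Lyu's theorem requires a strictly mean convex $C^{3,1}$ domain and $C^{3,1}$ boundary values. In all these results the bound is propagated inward from the boundary.

Purely interior estimates fail for $k\ge3$, by the examples of Pogorelov and Urbas \cite{Ur}. For $k=2$ and positive $f$ they were proved by Heinz \cite{Hz} in dimension two, by Warren-Yuan \cite{WY} and Qiu \cite{Qiu} in dimension three, and by Shankar-Yuan \cite{SY} in dimension four. Results under convexity assumptions include \cite{GQ,Mo,CJTZ}. The restrictions on dimension and convexity were removed in 2026; see the account and references in \cite{He}.

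These interior estimates depend on $\inf f$, and they cannot hold for all $f\ge0$, since $|x_1|$ solves \eqref{eq} with $f=0$. It is therefore natural to ask which zero sets are compatible with interior regularity. In the plane, solutions are convex and the obstruction is a line segment in $Z$; see \cite{Hz,Bl}. We show that in higher dimensions the obstruction is a minimal hypersurface.

Call a relatively closed set $S\subset\Omega$ \emph{minimal} if it has the following property: whenever $\phi\in C^2$, $\phi|_S$ has a local maximum at $x_0$, and $D\phi(x_0)\ne0$, the trace of $D^2\phi(x_0)$ on $D\phi(x_0)^\perp$ is nonpositive. This is the notion of an $(n-1,0)$ set studied by White \cite{Wh}. A properly embedded smooth hypersurface is minimal in this sense exactly when its mean curvature vanishes. Let $S_f$ be the union of all minimal sets contained in $Z$. It is closed in $\Omega$ by Lemma \ref{limit}.

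\begin{theorem}\label{thm1}
Every solution of \eqref{eq} belongs to $C^{1,1}_{\rm loc}(\Omega\setminus S_f)$. If $u$ is bounded and $K\subset\Omega\setminus S_f$ is compact, then
\[
\|D^2u\|_{L^\infty(K)}\le C,
\]
where $C$ depends only on $n$, $\Omega$, $K$, $f$ and an upper bound for $|u|$.
\end{theorem}

In particular, the theorem applies to the Dirichlet problem with merely continuous boundary values. The next result describes $S_f$ and shows that minimal hypersurfaces are a true obstruction.

\begin{theorem}\label{thm2}
If $Z$ is compact, or if $\mathcal H^{n-1}(Z)=0$, then $S_f=\emptyset$. If $f$ is smooth and has no zero of infinite order, the following statements are equivalent.
\begin{enumerate}
\item[(a)] Every solution of \eqref{eq} in every subdomain of $\Omega$ is locally $C^{1,1}$.
\item[(b)] $Z$ contains no nonempty piece of a smooth minimal hypersurface.
\end{enumerate}
\end{theorem}

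Small pieces of a minimal hypersurface $M\subset Z$ always carry singular solutions, but large pieces need not. Let $A$ be the second fundamental form of $M$. For a compact connected smooth domain $M'\subset M$, let $\mu(M')$ be the first Dirichlet eigenvalue of
\[
-\Delta_M-3|A|^2\quad\text{on }M'.
\]

\begin{theorem}\label{thm3}
Let $M$ be a connected smooth embedded minimal hypersurface which is a relatively open subset of $Z$, and let $M'\subset M$ be as above.
\begin{enumerate}
\item[(i)] If $\mu(M')<0$, then every solution of \eqref{eq} in $\Omega$ is $C^{1,1}$ near each point of $M$.
\item[(ii)] If $\mu(M')>0$, then there is a solution in a neighborhood of $M'$ which is not $C^{1,1}$ near any point of $M'$.
\end{enumerate}
\end{theorem}

Thus the threshold does not depend on how fast $f$ vanishes. It is stronger than stability for the area functional, where the coefficient of $|A|^2$ is $1$. The Simons cone, which minimizes area for $n\ge8$ \cite{BDG}, illustrates the difference.

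\begin{corollary}\label{cor}
Let $n=2m\ge4$ and $f=(|x'|^2-|x''|^2)^2$ on $\mathbb R^m\times\mathbb R^m$. If $n\le14$, every solution of \eqref{eq} in $B_1$ is locally $C^{1,1}$. If $n\ge16$, every compact subset of $Z\setminus\{0\}$ has a neighborhood carrying a solution that is singular along $Z$.
\end{corollary}

For $k\ge3$, minimal submanifolds support singularities even when the right-hand side is constant. The examples of Pogorelov and Urbas are singular along affine subspaces.

\begin{theorem}\label{thm4}
Let $3\le k\le n-1$, let $M$ be a smooth minimal submanifold of dimension $n-k+1$, and let $d$ be the distance to $M$. Near each point of $M$, the equation $\sigma_k[D^2u]=1$ has a viscosity solution with $d^{2-2/k}\le u\le2d^{2-2/k}$.
\end{theorem}

We indicate what is borrowed. Lemma \ref{jacobi} is a degenerate form of the almost Jacobi inequality of \cite{SY}. Lemma \ref{pog} is a Pogorelov estimate in the manner of Chou-Wang \cite{CW}; for degenerate versions see \cite{JJ}. Proposition \ref{positive}, the case $f>0$, is the known result mentioned above. We include a proof for completeness and claim no novelty for it or for its method. Minimal hypersurfaces have also appeared as singular sets in the $\sigma_k$-Loewner-Nirenberg problem \cite{LN}. The main new estimate is Proposition \ref{stable}, which yields the constant $3$.

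Some questions are not settled here. We do not treat the case $\mu(M')=0$, and we do not know whether the equivalence in Theorem \ref{thm2} holds for every $f\in C^{1,1}$. We also do not prove an interior version of the semiconvexity estimate of \cite{Lyu}.

Section 2 contains estimates for smooth solutions. Theorem \ref{thm1} is proved in Section 3. Section 4 constructs singular solutions and proves Theorem \ref{thm2}. Section 5 proves Theorem \ref{thm3} and Corollary \ref{cor}, and Section 6 proves Theorem \ref{thm4}.

\section{Interior estimates for smooth solutions}

In this section $u$ is a smooth admissible solution whose right-hand side satisfies
\begin{equation}\label{rhs}
f>0,\qquad \|f\|_{C^2}\le N,\qquad |Df|^2\le Nf.
\end{equation}
We set
\[
\Lambda=\Delta u,\quad F=F[u]=\Lambda I-D^2u,\quad L=F^{ij}\partial_{ij},\quad |\nabla g|^2=F^{ij}g_ig_j.
\]
At a given point we diagonalize $D^2u$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, and write
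\[
b^2=\sum_{i\ge2}\lambda_i^2,\qquad E=\sum_iF^{ii}\lambda_i^2 .
\]
Since $|D^2u|^2=\Lambda^2-2f$, we have
\begin{equation}\label{elem}
0<F\le2\Lambda I,\quad \lambda_1\ge\frac\Lambda n,\quad
F^{11}=\frac{2f+b^2}{\Lambda+\lambda_1},\quad F^{ii}\ge\frac\Lambda4\ \ (i\ge2).
\end{equation}
The last inequality holds because $2\lambda_i^2\le\Lambda^2$ when $i\ge2$ and $\lambda_i>0$. The rows of $F$ are divergence free. Differentiating the equation gives, for a constant vector $\xi$,
\begin{equation}\label{diff}
Lu=2f,\qquad Lu_\xi=f_\xi,\qquad Lu_{\xi\xi}=f_{\xi\xi}+|D^2u_\xi|^2-\Lambda_\xi^2 .
\end{equation}
For admissible $u$ and $w$, G\aa rding's inequality reads
\begin{equation}\label{garding}
F[w]:D^2u\ge2\sqrt{\sigma_2[D^2w]\,\sigma_2[D^2u]}.
\end{equation}

We use the interior gradient estimate of \cite{Tr,CW}. It states that a smooth $k$-admissible solution of $\sigma_k[D^2u]=f$ in $B_r$ satisfies $|Du(0)|\le C$, where $C$ depends only on $n$, $k$, $r$, $\sup|u|$ and $\|f^{1/k}\|_{C^{0,1}}$.

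\subsection{A Pogorelov estimate}

\begin{lemma}\label{jacobi}
We have $L\Lambda\ge-C$, with $C=C(n,N)$. There is $\theta=\theta(n)>0$ such that
\[
L\Lambda\ge\frac98\frac{|\nabla\Lambda|^2}{\Lambda}-C\qquad\text{wherever }b\le\theta\Lambda .
\]
\end{lemma}

\begin{proof}
Put $R_k=u_{kkk}^2+3\sum_{i\ne k}u_{iik}^2$. By \eqref{diff}, $L\Lambda\ge\Delta f+\sum_k(R_k-\Lambda_k^2)$ and $\Lambda\Lambda_k-f_k=\sum_i\lambda_iu_{iik}$. The Cauchy--Schwarz inequality gives
\[
R_k\ge\frac1{m_k}\Big(\Lambda_k-\frac{f_k}\Lambda\Big)^2,\qquad
m_k=\frac1{\Lambda^2}\Big(\lambda_k^2+\frac13\sum_{i\ne k}\lambda_i^2\Big)\ge\frac1{3n}.
\]
Let $\gamma_k=1/m_k-1$. Then $\gamma_k\ge1-m_k\ge2f/\Lambda^2$, so
\[
R_k-\Lambda_k^2\ge\gamma_k\Lambda_k^2-\frac{6n|\Lambda_kf_k|}{\Lambda}
\ge\frac{15}{16}\gamma_k\Lambda_k^2-C\frac{f_k^2}{f}.
\]
The first assertion follows from \eqref{rhs}.

Now let $b\le\theta\Lambda$, so that $\lambda_1\ge(1-\sqrt n\,\theta)\Lambda$. By \eqref{elem},
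\[
\gamma_1\ge1-m_1=\frac{2f+\frac23b^2}{\Lambda^2}\ge\frac23\Big(1+\frac{\lambda_1}\Lambda\Big)\frac{F^{11}}\Lambda .
\]
For $k\ge2$ we have $m_k\le\frac13+\theta^2$ and $F^{kk}\le(1+\theta)\Lambda$. If $\theta$ is small, it follows that $\frac{15}{16}\gamma_k\ge\frac98F^{kk}/\Lambda$ for every $k$.
\end{proof}

\begin{lemma}\label{pog}
Let $U\subset B_N$ be open, and let $u$ and $\eta$ be $C^4$ and $C^2$ on $\overline U$, respectively. Suppose that $|Du|+|\eta|+|D\eta|\le N$ and $L\eta\ge-N$ in $U$. Then
\[
\sup_U\eta_+^{16}\Lambda\le C\Big(1+\sup_{\partial U}\eta_+^{16}\Lambda\Big),\qquad C=C(n,N).
\]
\end{lemma}

\begin{proof}
Let $\psi=\frac12(|Du|^2+|x|^2)$. Then $L\psi\ge E+\Lambda-C$ and $|\nabla\psi|^2\le C(E+\Lambda)$. Fix $\varepsilon>0$ so small that $2\varepsilon^2|\nabla\psi|^2\le\frac\varepsilon2(E+\Lambda)$.

It suffices to bound $\eta\Lambda$ at an interior maximum of $\log\Lambda+16\log\eta+\varepsilon\psi$ on $\{\eta>0\}$. We may assume that $\Lambda\ge1$ there. At this point $D\log\Lambda+16D\log\eta+\varepsilon D\psi=0$, and
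\[
0\ge\frac{L\Lambda}\Lambda-|\nabla\log\Lambda|^2-16|\nabla\log\eta|^2-\frac C\eta+\varepsilon(E+\Lambda).
\]

If $b\le\theta\Lambda$, we use Lemma \ref{jacobi} together with
\[
16|\nabla\log\eta|^2\le\tfrac18|\nabla\log\Lambda|^2+\tfrac18\varepsilon^2|\nabla\psi|^2 .
\]
This gives $\varepsilon\Lambda\le C/\eta$.

If $b>\theta\Lambda$, we use $L\Lambda\ge-C$ and $|\nabla\log\Lambda|^2\le C\Lambda/\eta^2+2\varepsilon^2|\nabla\psi|^2$. This gives $\varepsilon E\le C\Lambda/\eta^2$. Since $E\ge\theta^2\Lambda^3/4$ by \eqref{elem}, again $\eta\Lambda\le C$.
\end{proof}

\subsection{Positive right-hand sides}

The barrier in the next proof is built from the test functions of \cite{GQ,SY}.

\begin{proposition}\label{positive}
Let $u$ be a smooth admissible solution in $B_{5R}$. Suppose that \eqref{rhs} holds, $|u|\le N$ and $f\ge1/N$. Then $\Delta u(0)\le C(n,N,R)$.
\end{proposition}

\begin{proof}
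By \cite{CNS} there is an admissible $w$ with $\sigma_2[D^2w]=f/4$ in $B_{4R}$ and $w=u$ on $\partial B_{4R}$. The comparison principle shows that $v=w-u$ satisfies
\begin{equation}\label{vb}
0\le v\le C(16R^2-|x|^2).
\end{equation}
Both $Du$ and $Dw$ are bounded on compact subsets of $B_{4R}$. We claim that $v(0)\ge\delta>0$, with $\delta$ depending only on the data. In proving the claim, $\Lambda$, $F$, $L$, $E$ and $\lambda_i$ refer to $w$. By \eqref{garding}, $Lv\le-f/2$.

For a fixed cutoff function $\zeta\ge0$ supported in $B_R$, integration by parts gives
\[
\frac12\int f\zeta\le-\int v\,L\zeta\le C\sup_{B_R}v\int_{B_R}\Delta w\le C\sup_{B_R}v .
\]
Hence $v\ge c$ on a ball $B_r(y)$ with $|y|\le R$, where $c>0$ and $r\in(0,R)$ depend only on the data. On the annulus $r\le|x-y|\le2R$ consider
\[
\psi=w-(x-y)\cdot Dw+\frac\varepsilon2|Dw|^2-\frac T2|x-y|^2 ,
\]
where $\varepsilon$ is fixed so that $\varepsilon|Dw|\le r/(4\sqrt n)$, and $T\ge1$ is large. Since $\Lambda\ge\sqrt{f/2}\ge c$,
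\[
L\psi\ge\varepsilon E-nT\Lambda,\qquad \psi_i=-(T+\lambda_i)(x-y)_i+\varepsilon\lambda_iw_i .
\]

If $\lambda_n<-T/3$, then $E\ge T^2\Lambda/9$, and so $L\psi>0$ provided $T>9n/\varepsilon$. Otherwise $T+\lambda_i\ge\frac12(T+|\lambda_i|)$ for all $i$. Choosing $i$ with $|(x-y)_i|\ge r/\sqrt n$, we get $|\psi_i|\ge c(1+|\lambda_i|)$. By \eqref{elem} and $f\ge1/N$,
\[
|\nabla\psi|^2\ge cF^{ii}(1+\lambda_i^2)\ge c\Lambda .
\]
In both cases $Le^{\alpha\psi}>0$ for a large constant $\alpha$.

We also require $T$ to be so large that $\psi\le-\frac32TR^2$ on $|x-y|=2R$ and $\psi(0)\ge-TR^2$. The maximum principle then gives
\[
v\ge\tau\big(e^{\alpha\psi}-e^{-3\alpha TR^2/2}\big)
\]
in the annulus, for a small $\tau>0$ depending only on the data. This proves the claim.

Now apply Lemma \ref{pog} to $u$ with $\eta=v-\delta/2$. We have $F[u]:D^2\eta\ge-2f$, and by \eqref{vb} the function $\eta$ is negative on a fixed sphere inside $B_{4R}$.
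\end{proof}

\section{The blow-up set}

\subsection{Approximation}

Let $D\Subset\Omega$ be a smooth domain. An \emph{approximating sequence} in $D$ is a uniformly bounded sequence of smooth admissible functions $u_j$ such that the functions $f_j=\sigma_2[D^2u_j]$ converge uniformly to $f$ and satisfy \eqref{rhs} with a fixed $N$. Its gradients are locally uniformly bounded.

We use the following theorem of B.~Guan \cite{G1,G2}. Let $D$ be a bounded smooth domain, let $g\in C^\infty(\overline D)$ be positive, and let $\underline v\in C^\infty(\overline D)$ be $k$-admissible with $\sigma_k[D^2\underline v]\ge g$. Then there is a $k$-admissible $v\in C^\infty(\overline D)$ with $\sigma_k[D^2v]=g$ in $D$ and $v=\underline v$ on $\partial D$.

\begin{lemma}\label{approx}
Let $\underline u\le\overline u$ be a continuous subsolution and a continuous supersolution of \eqref{eq}. There is an approximating sequence in $D$ such that $\underline u-o(1)\le u_j\le\overline u+o(1)$ uniformly in $D$. The functions $f_j$ depend only on $f$ and $D$.
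\end{lemma}

\begin{proof}
Let $\rho_j$ be standard mollifiers, and let $f_j=f*\rho_j+\epsilon_j$, where $\epsilon_j\to0$ is chosen so that $f_j>f$ on $\overline D$. These functions are nonnegative and uniformly $C^{1,1}$ on a fixed neighborhood of $\overline D$. Taylor's formula therefore gives \eqref{rhs}.

The subsolution property is equivalent to a family of linear inequalities with constant coefficients, by \eqref{garding}. Hence $D^2(\underline u*\rho_j)\in\overline\Gamma_2$ and $\sigma_2^{1/2}[D^2(\underline u*\rho_j)]\ge\sqrt f*\rho_j$; see \cite{Tr}. For suitable $\delta_j\to0$, the function $\underline u_j=\underline u*\rho_j+\delta_j|x|^2$ is thus an admissible subsolution for $f_j$.

Let $u_j$ be the solution with the boundary values of $\underline u_j$. Then $u_j\ge\underline u_j$. Since $f_j>f$, the difference $u_j-\overline u$ has no interior maximum, which gives the upper bound.
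\end{proof}

The \emph{blow-up set} $\Sigma$ of an approximating sequence consists of the points of $D$ having no neighborhood on which the $\Delta u_j$ are uniformly bounded. It is closed in $D$. Since $|D^2u_j|\le\Delta u_j$, a uniform limit of the $u_j$ is locally $C^{1,1}$ in $D\setminus\Sigma$.

\begin{proposition}\label{blow}
The blow-up set is contained in $Z$ and is minimal in $D$.
\end{proposition}

\begin{proof}
The inclusion follows from Proposition \ref{positive}. Suppose that $\phi|_\Sigma$ has a local maximum at $x_0$, that $D\phi(x_0)\ne0$, and that $D^2\phi(x_0)$ has positive trace on $D\phi(x_0)^\perp$. For a unit vector $\nu$ we have
\begin{equation}\label{rank}
\sigma_2[H+T\nu\otimes\nu]=\sigma_2[H]+T\tr(H|_{\nu^\perp}).
\end{equation}
Thus, for large $T$, the function $\widetilde\phi=e^{T\phi}-e^{T\phi(x_0)}-|x-x_0|^4$ is admissible on a small closed ball $\overline B$ about $x_0$. It vanishes at $x_0$ and is negative on $\Sigma\cap\partial B$.

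Choose $\tau>0$ so that $\eta=\widetilde\phi+\tau$ is still negative on $\Sigma\cap\partial B$. Then the $\Delta u_j$ are uniformly bounded on the compact set $\partial B\cap\{\eta\ge0\}$. Moreover $F[u_j]:D^2\eta\ge0$ by \eqref{garding}. Lemma \ref{pog} now bounds $\Delta u_j$ near $x_0$, which is a contradiction.
\end{proof}

\subsection{Minimal sets}

The first and third lemmas below are versions of facts in \cite{Wh}.

\begin{lemma}\label{limit}
Let $D_i$ be open sets increasing to $\Omega$, and let $S_i$ be minimal in $D_i$. Then the set $S$ of all subsequential limits in $\Omega$ of points $x_i\in S_i$ is minimal.
\end{lemma}

\begin{proof}
The set $S$ is closed. Let $\phi$ be a test function at $x_0\in S$. After subtracting $|x-x_0|^4$, we may assume that the maximum is strict. Along a subsequence, $\phi|_{S_i}$ then has local maxima at points converging to $x_0$. The trace inequality at these points passes to the limit.
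\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $K'\subset\Omega\setminus S_f$ be a compact neighborhood of $K$. By Lemma \ref{limit}, there is a smooth domain $D$ with $K'\subset D\Subset\Omega$ such that no minimal subset of $Z\cap D$ meets $K'$. By Proposition \ref{blow}, every approximating sequence in $D$ has uniformly bounded Hessians on $K'$. Lemma \ref{approx} with $\underline u=\overline u=u$ shows that $u$ is $C^{1,1}$ near $K$.

Suppose that the estimate failed for a bounded sequence of solutions. Choosing one sufficiently accurate approximation of each of them, we would obtain an approximating sequence with unbounded Hessians on $K'$. This is impossible.
\end{proof}

\begin{lemma}\label{size}
A nonempty minimal set $S$ is not compact, and $\mathcal H^{n-1}(S)>0$.
\end{lemma}

\begin{proof}
If $S$ were compact, we could test with $|x-a|^2$, where $a\notin S$, and obtain a contradiction. For the second assertion we may assume that $S$ has empty interior. Consider the convex function
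\[
g(a)=\max_{x\in\overline S}\big(a\cdot x-\tfrac12|x|^2\big).
\]
Let $a\notin S$ be close to a point of $S$, and let $g$ be twice differentiable at $a$, with Hessian $H\ge0$. Then $x_0=Dg(a)$ is the point of $S$ nearest to $a$. For $x\in S$ near $x_0$, evaluate $g$ at $a+(H+\epsilon I)^{-1}(x-x_0)$. This gives
\[
\phi(x):=a\cdot x-\tfrac12|x|^2+\tfrac12(H+\epsilon I)^{-1}(x-x_0)\cdot(x-x_0)\le g(a)=\phi(x_0).
\]
Since $D\phi(x_0)=a-x_0\ne0$, the trace of $(H+\epsilon I)^{-1}$ on a hyperplane is at most $n-1$. Letting $\epsilon\to0$, we see that $H$ has rank at least $n-1$.

By Alexandrov's theorem, $Dg$ therefore agrees on a set of positive measure with a $C^1$ map of rank at least $n-1$, and it maps this set into $S$. Fubini's theorem and the area formula give $\mathcal H^{n-1}(S)>0$.
\end{proof}

From now on, $d$ denotes a local signed distance to a smooth hypersurface $M$, and $\pi$ is the nearest point projection. A function $g$ on $M$ is extended as $g\circ\pi$. On $M$, the tangential trace of the Hessian of this extension is $\Delta_Mg$, and its normal-normal entry is zero.

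\begin{lemma}\label{const}
If a minimal set $S$ is contained in a smooth hypersurface $M$, then $S$ is open in $M$ and the mean curvature of $M$ vanishes on $S$.
\end{lemma}

\begin{proof}
Testing with $\pm d$ gives $\Delta d=0$ on $S$. If $S$ is not open in $M$, there is a coordinate ball $\{|z-z_0|<r\}\subset M\setminus S$ whose boundary meets $S$ at a point $x_0$. For large $T$, the function $g=e^{-T|z-z_0|^2}$ satisfies $\Delta_Mg(x_0)>0$.

The restriction of $\phi=d+\epsilon g$ to $S$ has a local maximum at $x_0$. The trace of $D^2\phi$ on $D\phi^\perp$ at $x_0$ is $\epsilon\Delta_Mg(x_0)+O(\epsilon^2)$. This is positive for small $\epsilon>0$, a contradiction.
\end{proof}

\section{Singular solutions along minimal hypersurfaces}

\begin{proposition}\label{sing}
Let $M\subset Z$ be a smooth minimal hypersurface, and let $\mu(M')>0$. For some $s\in(1,2)$, there is a solution of \eqref{eq} in a neighborhood of $M'$ with $c|d|^s\le u\le C|d|^s$.
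\end{proposition}

\begin{proof}
Put
\[
\kappa(s)=\frac{s(s-\frac12)}{(s-1)^2},\qquad\text{so that }\kappa(2)=3 .
\]
Take $s<2$ close to $2$, and take the first Dirichlet eigenfunction of $-\Delta_M-\kappa(s)|A|^2$ on a slightly larger domain. This gives a function $\psi>0$ with $\Delta_M\psi+\kappa(s)|A|^2\psi<0$ on a compact neighborhood of $M'$ in $M$. Let $g=\psi^{1-s}$ and $\underline u=|d|^sg$.

We compute on the side $d>0$, with $\nu=Dd$ and tangential indices $\alpha,\beta$. Let $\kappa_i$ be the principal curvatures of $M$. Since $\sum\kappa_i=0$,
\begin{equation}\label{ric}
\Delta d=-\sum_i\frac{\kappa_i}{1-d\kappa_i}=-d|A|^2+O(d^2),\qquad \Delta d\le0 .
\end{equation}
We have
\begin{gather*}
\underline u_{\nu\nu}=s(s-1)d^{s-2}g,\qquad \underline u_{\nu\alpha}=sd^{s-1}g_\alpha+O(d^s),\qquad
\underline u_{\alpha\beta}=sd^{s-1}g\,d_{\alpha\beta}+O(d^s),\\
\sum_\alpha\underline u_{\alpha\alpha}=d^s(\Delta_Mg-sg|A|^2)+O(d^{s+1}).
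\end{gather*}
Consequently $\Delta\underline u>0$ for small $d$, and
\begin{align*}
d^{2-2s}\sigma_2[D^2\underline u]
&=s(s-1)g(\Delta_Mg-sg|A|^2)-s^2|Dg|^2-\tfrac12s^2g^2|A|^2+O(d)\\
&=-s(s-1)^2g^2\,\frac{\Delta_M\psi+\kappa(s)|A|^2\psi}{\psi}+O(d).
\end{align*}
The same holds on the other side of $M$. Since $f\ge0$ vanishes on $M$, we have $f\le Cd^2$. As $2s-2<2$, it follows that $\sigma_2[D^2\underline u]\ge f$ in a thin tube, away from $M$. No $C^2$ function touches $\underline u$ from above at a point of $M$. Thus $\underline u$ is a subsolution in the tube.

Let $\overline u=(\max g)|d|^s$. A matrix in $\Gamma_2$ has positive trace on every hyperplane. Away from $M$, the tangential trace of $D^2\overline u$ is nonpositive by \eqref{ric}. A function touching $\overline u$ from below at a point of $M$ has zero gradient there and a local maximum on $M$, so its tangential trace is also nonpositive. Hence no admissible function touches $\overline u$ from below, and $\overline u$ is a supersolution.

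Apply Lemma \ref{approx} in a smooth domain containing $M'$ and compactly contained in the tube. By the gradient estimate, a subsequence converges locally uniformly to a solution lying between $\underline u$ and $\overline u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The first assertion follows from Lemma \ref{size}. Small domains $M'$ have $\mu(M')>0$, so Proposition \ref{sing} shows that (a) implies (b).

Assume (b). Every zero of $f$ has finite order, and so lies in one of the smooth hypersurfaces $\{\partial^\beta f=0,\ D\partial^\beta f\ne0\}$. Hence $Z$ is covered by countably many compact subsets of smooth hypersurfaces. Let $S\subset Z$ be a nonempty minimal set in a subdomain. By Baire's theorem, a nonempty relatively open part of $S$ lies in a single smooth hypersurface. Lemma \ref{const} then contradicts (b). Thus no such $S$ exists, and Theorem \ref{thm1} gives (a).
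\end{proof}

\section{Stability of the blow-up set}

\begin{proposition}\label{stable}
Let $\Sigma$ be the blow-up set of an approximating sequence in $D$. Let $M\subset D$ be a smooth minimal hypersurface, and suppose that $\Sigma$ is contained in $M$ in a neighborhood of $M'$. If $\mu(M')<0$, then $\Sigma$ does not meet the interior of $M'$.
\end{proposition}

Where $\Delta u_j$ is very large, the hyperplanes orthogonal to the top eigenvector of $D^2u_j$ behave like tangent planes of minimal hypersurfaces. Their curvature enters the equation for $\log\Delta u_j$ with the coefficient $3$. We add a large multiple of the tangential trace to $\Delta u_j$ in order to compare this curvature with that of $M$.

\begin{proof}
Choose $a>0$ so large that, with $\kappa=6a/(3+2a)<3$, the first Dirichlet eigenfunction $\phi$ of $-\Delta_M-\kappa|A|^2$ on $M'$ satisfies
\begin{equation}\label{eig}
\phi>0,\qquad\Delta_M\phi+\kappa|A|^2\phi>0\qquad\text{in the interior of }M'.
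\end{equation}
For $X\subset M$, let $\mathcal T(X)=\{|d|\le\delta,\ \pi\in X\}$, where $\delta$ is small and fixed below. Only $d^2$ and $Dd\otimes Dd$ are needed globally, so $M$ need not be orientable.

\smallskip
\emph{Step 1. Control near $\partial M'$.}
Extend $\phi$ smoothly across $\partial M'$. By the Hopf lemma there is $\tau>0$ such that the collar $\mathcal C=\{-2\tau\le\phi\le\tau\}$ is compact and $D\phi\ne0$ on $\mathcal C$. For large $T$, the function $\zeta=e^{T\phi}-e^{-T\tau}$ satisfies $\Delta_M\zeta>0$ on $\mathcal C$.

By \eqref{rank}, $\eta=\zeta+T'd^2$ is admissible on $\mathcal T(\mathcal C)$ if $T'$ is large and $\delta$ is small. We may also assume that $\eta<0$ over $\{\phi=-2\tau\}$, and that $\Sigma$ meets $\mathcal T(M'\cup\mathcal C)$ only in $M$. Lemma \ref{pog} on $\mathcal T(\mathcal C)$ gives
\begin{equation}\label{doub}
\sup_{\mathcal T(M')}\Delta u_j\le C(1+R_j),\qquad R_j:=\sup_{\mathcal T(\{\phi\ge\tau\})}\Delta u_j .
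\end{equation}
It remains to show that $R_j$ is bounded. Suppose instead that $R_j\to\infty$ along a subsequence.

\smallskip
\emph{Step 2. The test function.}
We drop the index $j$ from $u$ and $f$, and set
\[
h=\frac{D^2u}\Lambda,\quad t_i=\frac{\Lambda_i}\Lambda,\quad P=I-Dd\otimes Dd,\quad G=1+aP:h,\quad U=\Lambda G.
\]
We also write $\bar F=F/\Lambda=I-h$, $\bar L=L/\Lambda$ and $\bar E=E/\Lambda$. Then $\tr h=1$, $|h|\le1$ and $P:h=\bar F(Dd,Dd)\in(0,2)$. In particular $1\le G\le1+2a$.

For a positive integer $m$, maximize $\log U+\Psi$ on $\mathcal T(M')$, where
\[
\Psi=\log\phi+\frac1{2m}|Du|^2+md^2 .
\]
The maximum is at least $\log(\tau R_j)$. For fixed $m$, the value of $\Lambda$ at the maximum point therefore tends to infinity with $j$. Hence the distance of this point to $M$ tends to zero. Choose $j=j(m)$ so large that the maximum point $x_m$ satisfies $\Lambda\ge m$ and $|d|\le\min\{m^{-2},\delta/2\}$, and that $R_j\ge1$. By \eqref{doub}, $\phi(x_m)\ge c>0$ with $c$ independent of $m$.

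From now on all quantities are evaluated at $x_m$, in coordinates diagonalizing $D^2u$. Constants are independent of $m$, and limits are taken as $m\to\infty$ along a subsequence. The first derivative condition is
\begin{equation}\label{first}
t_i=-\Psi_i-\frac{G_i}G,\qquad \Psi_i=\frac{\phi_i}\phi+\frac{\lambda_iu_i}m+o(1).
\end{equation}
The second derivative condition is
\begin{equation}\label{second}
0\ge\frac{LU}{\Lambda^2G}-\bar F^{ii}\Psi_i^2+\frac{\bar L\phi}\phi-\bar F^{ii}\frac{\phi_i^2}{\phi^2}
+\frac{\bar E}m+2m\bar F(Dd,Dd)+o(1).
\end{equation}

To estimate $LU$, note that
\begin{equation}\label{third}
u_{ikl}=\Lambda(\partial_ih_{kl}+t_ih_{kl}),\qquad h:\partial_ih=\frac{2ft_i-f_i}{\Lambda^2}.
\end{equation}
The second identity follows by differentiating $|h|^2=1-2f/\Lambda^2$. For a constant unit vector $\xi$, formulas \eqref{diff}, \eqref{third} and \eqref{rhs} give
\[
Lu_{\xi\xi}=f_{\xi\xi}+\Lambda^2|\partial_\xi h|^2+2ft_\xi^2-2t_\xi f_\xi\ge\Lambda^2|\partial_\xi h|^2-C .
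\]
Since $U=(I+aP):D^2u$, it follows that
\begin{equation}\label{LU}
\frac{LU}{\Lambda^2}\ge|Dh|^2+aP^{kl}\,\partial_kh:\partial_lh
+2a\bar F^{ii}\,\partial_iP:(\partial_ih+t_ih)+a\,h:\bar LP+o(1).
\end{equation}

We have $|DG|\le C(1+|Dh|)$, and \eqref{first} gives
\begin{equation}\label{tb}
\bar F^{ii}\Psi_i^2\le C\Big(1+\frac{\bar E}{m^2}\Big),\qquad
\bar F^{ii}t_i^2\le C\Big(1+|Dh|^2+\frac{\bar E}{m^2}\Big).
\end{equation}
The third term on the right of \eqref{LU} is therefore at least $-C(1+|Dh|+\sqrt{\bar E}/m)$. Inserting these bounds in \eqref{second}, we obtain for large $m$
\begin{equation}\label{bounded}
|Dh|^2+\frac{\bar E}m+m\bar F(Dd,Dd)\le C .
\end{equation}

\smallskip
\emph{Step 3. Passage to the limit.}
We may assume that the points $x_m$, the frames, and the tensors $Dh$ converge. The limit point lies in the interior of $M'$. Let $\nu=Dd$ and $A=D^2d$ at that point.

By \eqref{bounded}, $h(Dd,Dd)\to1$. Since $|h|\le1$, this forces $h\to\nu\otimes\nu$. Thus we may take $e_1\to\nu$, and we have $\bar F\to P$ and $G\to1$. Greek indices now range over $2,\dots,n$.

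Also $\bar E/m^2\to0$, and hence $\lambda_\alpha/m\to0$ by \eqref{elem}. Writing $|D_M\log\phi|$ for the length of the gradient at the limit point, we deduce from \eqref{first} that
\begin{equation}\label{lim1}
\bar F^{ii}\Psi_i^2\to|D_M\log\phi|^2,\qquad
\frac{\bar L\phi}\phi-\bar F^{ii}\frac{\phi_i^2}{\phi^2}\to\frac{\Delta_M\phi}\phi-|D_M\log\phi|^2 .
\end{equation}

The $t_\alpha$ are bounded by \eqref{tb}. The second identity in \eqref{third} therefore gives $\partial_\alpha h_{11}\to0$. Since $\tr\partial_\alpha h=0$ and $\partial_iP:\nu\otimes\nu=0$ at the limit point, we get $G_\alpha\to0$. Hence $t_\alpha\to-\phi_\alpha/\phi$. Moreover $|t_1|\le C(1+\Lambda/m)$, so
\[
|t_1h_{\alpha\alpha}|\le C\Big(|h_{\alpha\alpha}|+\frac{|\lambda_\alpha|}m\Big)\to0 .
\]

The symmetry of $u_{ikl}$ in \eqref{third} gives
\[
\partial_1h_{1\alpha}=\partial_\alpha h_{11}+t_\alpha h_{11},\qquad
\partial_\beta h_{1\alpha}=\partial_1h_{\alpha\beta}+t_1h_{\alpha\beta}.
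\]
Thus $\partial_1h_{1\alpha}\to-\phi_\alpha/\phi$, while $\partial_\beta h_{1\alpha}$ and $\partial_1h_{\alpha\beta}$ have a common limit $B_{\alpha\beta}$. Counting these entries, we find
\[
\lim|Dh|^2\ge3|B|^2+2|D_M\log\phi|^2,\qquad \lim P^{kl}\,\partial_kh:\partial_lh\ge2|B|^2 .
\]

Next we use $\partial_iP_{kl}=-d_{ki}d_l-d_kd_{li}$, together with the identities $d_kd_{ki}=0$ and $d_kd_{kij}=-d_{ki}d_{kj}$. They yield
\[
\bar F^{ii}\,\partial_iP:\partial_ih\to-2A:B,\qquad
\bar F^{ii}t_i\,\partial_iP:h\to0,\qquad
h:\bar LP\to2|A|^2 .
\]
In the second limit we used that $\bar F^{ii}t_i$ is bounded. By \eqref{LU},
\[
\liminf\frac{LU}{\Lambda^2G}\ge3|B|^2+2a|B-A|^2+2|D_M\log\phi|^2 .
\]

Combine this with \eqref{second} and \eqref{lim1}, and discard the two nonnegative terms containing $m$. The gradient terms cancel, and
\[
0\ge3|B|^2+2a|B-A|^2+\frac{\Delta_M\phi}\phi\ge\frac{6a}{3+2a}|A|^2+\frac{\Delta_M\phi}\phi .
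\]
This contradicts \eqref{eig}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Part (ii) is Proposition \ref{sing}. For (i), let $x\in M$. Enlarge $M'$ so that it contains $x$ in its interior; this does not increase $\mu(M')$. Choose a smooth domain $D$ with $M'\subset D\Subset\Omega$, and approximate $u$ by Lemma \ref{approx}.

By Proposition \ref{blow}, the blow-up set lies in $Z$, which coincides with $M$ near $M'$. Proposition \ref{stable} shows that $x$ is not a blow-up point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The set $M=Z\setminus\{0\}$ is a connected minimal cone of dimension $n-1$, with $|A|^2=(n-2)/|x|^2$. The sharp constant in Hardy's inequality on $M\cap B_r$ is $(n-3)^2/4$ for every $r$.

If $n\ge16$, then $3(n-2)<(n-3)^2/4$. Hence $\mu(M')>0$ for all $M'$, and Theorem \ref{thm3}(ii) applies.

If $4\le n\le14$, then $3(n-2)>(n-3)^2/4$. Hence $\mu(M\cap\{r_1\le|x|\le r_2\})<0$ whenever $r_2/r_1$ is large. Approximate $u$ in $B_r$, $r<1$. By Propositions \ref{blow} and \ref{stable}, the blow-up set is a minimal subset of $\{0\}$. It is empty by Lemma \ref{size}.
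\end{proof}

\section{Curved singular sets for the $k$-Hessian equation}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $0\in M$ and $s=2-2/k\in(1,2)$. Set $g=1+T|\pi(x)|^2$ and $\underline u=d^sg$, where $T$ is large. We work in a ball of radius much smaller than $1/T$. There $1\le g\le2$ and $|Dg|\le C$. By minimality, $\Delta_Mg=2(n-k+1)T$.

For $x\notin M$, split $\mathbb R^n$ into the normal and tangent spaces of $M$ at $\pi(x)$. Let $\kappa_i$ be the principal curvatures in the direction $Dd$. The matrix $d^{2-s}D^2(d^s)$ is block diagonal. Its normal eigenvalues are $s(s-1),s,\dots,s$, and its tangential eigenvalues are $-sd\kappa_i/(1-d\kappa_i)$. As in \eqref{ric}, the sum of the tangential eigenvalues is nonpositive and is $O(d^2)$.

It follows that $H=d^{2-s}D^2\underline u$ has a positive definite normal block of size $k-1$, comparable to the identity. All its other entries are $O(d)$, and its tangential trace is $d^2(\Delta_Mg+O(1))$. These bounds are independent of $T$. Expanding the principal minors gives $\sigma_l[H]>0$ for $l<k$, and
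\[
\sigma_k[H]\ge d^2(cT-C)\ge d^2=d^{k(2-s)}
\]
for large $T$. Thus $\sigma_k[D^2\underline u]\ge1$ away from $M$. No $C^2$ function touches $\underline u$ from above on $M$, so $\underline u$ is a subsolution.

A matrix in $\Gamma_k$ has positive trace on every subspace of dimension $n-k+1$. As in Proposition \ref{sing}, no $k$-admissible function touches $2d^s$ from below, so $2d^s$ is a supersolution. The proof of Lemma \ref{approx} applies unchanged to $\sigma_k[D^2u]=1$. Together with the gradient estimate, it yields a solution between $\underline u$ and $2d^s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bl} Z. B\l ocki, \emph{Interior regularity of the degenerate Monge-Amp\`ere equation}, Bull. Austral. Math. Soc. 68 (2003), 81--92.

\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969), 243--268.

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985), 261--301.

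\bibitem{CJTZ} R. Chen, H. Jian, X. Tu and X. Zhou, \emph{Regularity for convex viscosity solutions of $\sigma_2$ equation}, arXiv:2605.30823.

\bibitem{CW} K.-S. Chou and X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. 54 (2001), 1029--1064.

\bibitem{G1} B. Guan, \emph{The Dirichlet problem for Hessian equations on Riemannian manifolds}, Calc. Var. Partial Differential Equations 8 (1999), 45--69.

\bibitem{G2} B. Guan, \emph{The Dirichlet problem for fully nonlinear elliptic equations on Riemannian manifolds}, Adv. Math. 415 (2023).

\bibitem{GQ} P. Guan and G. Qiu, \emph{Interior $C^2$ regularity of convex solutions to prescribing scalar curvature equations}, Duke Math. J. 168 (2019), 1641--1663.

\bibitem{GTW} P. Guan, N. S. Trudinger and X.-J. Wang, \emph{On the Dirichlet problem for degenerate Monge-Amp\`ere equations}, Acta Math. 182 (1999), 87--104.

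\bibitem{He} R. He, \emph{Gradient estimates for Hessian equations with measure data}, arXiv:2610.38846.

\bibitem{Hz} E. Heinz, \emph{On elliptic Monge-Amp\`ere equations and Weyl's embedding problem}, J. Analyse Math. 7 (1959), 1--52.

\bibitem{ITW} N. Ivochkina, N. S. Trudinger and X.-J. Wang, \emph{The Dirichlet problem for degenerate Hessian equations}, Comm. Partial Differential Equations 29 (2004), 219--235.

\bibitem{JJ} H. Jiao and Y. Jiao, \emph{The Pogorelov estimates for degenerate curvature equations}, Int. Math. Res. Not. (2024).

\bibitem{Kr} N. V. Krylov, \emph{On the general notion of fully nonlinear second-order elliptic equations}, Trans. Amer. Math. Soc. 347 (1995), 857--895.

\bibitem{LN} Y. Y. Li and L. Nguyen, \emph{Solutions to the $\sigma_k$-Loewner-Nirenberg problem on annuli are locally Lipschitz and not differentiable}, J. Math. Study 54 (2021), 123--141.

\bibitem{Lyu} Y. Lyu, \emph{On the Dirichlet problem for the degenerate $2$-Hessian equation}, arXiv:2610.06853.

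\bibitem{Mo} C. Mooney, \emph{Strict $2$-convexity of convex solutions to the quadratic Hessian equation}, Proc. Amer. Math. Soc. 149 (2021), 2473--2477.

\bibitem{Qiu} G. Qiu, \emph{Interior Hessian estimates for $\sigma_2$ equations in dimension three}, Front. Math. 19 (2024).

\bibitem{SY} R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-$2$ equation in dimension four}, Ann. of Math. 201 (2025), 489--513.

\bibitem{Tr} N. S. Trudinger, \emph{Weak solutions of Hessian equations}, Comm. Partial Differential Equations 22 (1997), 1251--1261.

\bibitem{Ur} J. Urbas, \emph{On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. 39 (1990), 355--382.

\bibitem{WY} M. Warren and Y. Yuan, \emph{Hessian estimates for the sigma-$2$ equation in dimension $3$}, Comm. Pure Appl. Math. 62 (2009), 305--321.

\bibitem{Wh} B. White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. 102 (2016), 501--535.

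\end{thebibliography}
\end{document}
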